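\documentclass[12pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\ff}{{\mathbf f}}
\newcommand{\FF}{{\mathbf F}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Sharp variation of cubic ergodic averages]{Sharp norm-variation and pointwise variation of cubic ergodic averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact range of exponents in the norm-variation estimate for cubic ergodic averages of $d\ge1$ commuting measure-preserving transformations. We also quantify their almost everywhere convergence by $\varrho$-variation estimates for all $\varrho>2$ and a jump estimate at $\varrho=2$, valid down to the optimal integrability class $L^{2^{d-1}}$. The main tool is a dyadic telescoping argument with a dual function that depends on the scale.
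\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $d\ge1$. By a \emph{system} we mean a probability space $(X,\mathcal F,\mu)$ with commuting measure-preserving maps $T_1,\dots,T_d$ of $X$, which need not be invertible or ergodic. Put
\[Q_0=\{0,1\}^d,\qquad Q=Q_0\setminus\{0\},\]
and write $T^k=T_1^{k_1}\cdots T_d^{k_d}$ and $j\odot k=(j_1k_1,\dots,j_dk_d)$. The cubic ergodic averages of a tuple $\ff=(f_j)_{j\in Q}$ of complex-valued measurable functions are
\begin{equation}\label{cubic}
M_n(\ff)(x)=\frac1{n^d}\sum_{k\in\{0,\dots,n-1\}^d}\ \prod_{j\in Q}f_j(T^{j\odot k}x),\qquad n\ge1.
\end{equation}
Our first result identifies the exponents for which they have bounded norm-variation.

\begin{theorem}\label{thm:norm}
Let $1\le p<\infty$ and $\varrho\ge\max\{2,p\}$. There is a constant $C$, depending only on $d$ and $\varrho$, such that for every system, all positive integers $n_0<\dots<n_I$, and every $\ff$ with $\|f_j\|_{L^\infty(X)}\le1$ for $j\in Q$,
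\begin{equation}\label{normvar}
\sum_{i=1}^I\Big\|\max_{n_{i-1}\le n\le n_i}|M_n(\ff)-M_{n_{i-1}}(\ff)|\Big\|_{L^p(X)}^\varrho\le C.
\end{equation}
If $0<\varrho<\max\{2,p\}$, no such constant exists, even when the maximum is replaced by the single term $n=n_i$.
\end{theorem}

The second result is pointwise. For a sequence $(a_n)$ let
\[V^\varrho(a_n)=\sup_{I,\ n_0<\dots<n_I}\Big(\sum_{i=1}^I|a_{n_i}-a_{n_{i-1}}|^\varrho\Big)^{1/\varrho}.\]
For $\lambda>0$ let $N_\lambda(a_n)$ be the supremum of all $I\ge0$ for which there are indices $m_1<n_1\le m_2<\dots\le m_I<n_I$ with $|a_{n_i}-a_{m_i}|>\lambda$ for each $i$.

\begin{theorem}\label{thm:point}
Let $\varrho>2$. The following bounds hold for every system and every $\lambda>0$, with $C$ depending only on $d$ and the exponents.

\textup{(a)} If $\|f_j\|_{L^\infty(X)}\le1$ for $j\in Q$, then
\[\int_XV^\varrho(M_n(\ff))^\varrho\,d\mu+\lambda^2\int_XN_\lambda(M_n(\ff))\,d\mu\le C.\]

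\textup{(b)} If $2^{d-1}\le p_j\le2^d$ for $j\in Q$ and $1/p=\sum_{j\in Q}1/p_j$, then
\begin{equation}\label{weak}
\|V^\varrho(M_n(\ff))\|_{L^{p,\infty}(X)}+\|\lambda N_\lambda(M_n(\ff))^{1/2}\|_{L^{p,\infty}(X)}\le C\prod_{j\in Q}\|f_j\|_{L^{p_j}(X)}.
\end{equation}
One may replace $L^{p,\infty}$ by $L^p$ in both terms if $2^{d-1}<p_j<2^d$ for all $j$, and in the first term if $p_j=2^d$ for all $j$.

The bounds for $V^\varrho$ are false for $\varrho=2$. When all $p_j$ equal $s$, the bound \eqref{weak} is false for $s<2^{d-1}$, and the $L^p$ bound for $V^\varrho$ is false for $s=2^{d-1}$.
\end{theorem}

The averages \eqref{cubic} converge in $L^2$ by theorems of Austin \cite{Au} and Host \cite{H}. They converge almost everywhere by work of Donoso and Sun \cite{DS16,DS18}, which followed results for a single transformation in \cite{As,CF,HSY}. Theorem \ref{thm:point} gives another proof of these convergence results. For $d=1$ the estimates above are classical, see \cite{B,JOR,JKRW}.

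The closest earlier work is that of Durcik and \v Skreb \cite{DSk}. For $d\ge2$ they proved \eqref{normvar}, without the maximum, in the range
\[\varrho>\max\{2,\,p(2^d-1)/2^{d-1}\},\]
which for $p=2$ is $\varrho>4-2^{2-d}$. They asked for the sharp norm-variation bounds, and for a quantitative form of pointwise convergence. Theorems \ref{thm:norm} and \ref{thm:point} answer these two questions. We know of no earlier pointwise variation, jump, or oscillation estimate for \eqref{cubic} with $d\ge2$. Theorem \ref{thm:point} does not cover every H\"older tuple. In particular, for $d\ge2$ and bounded $f_j$ we do not know whether $V^\varrho(M_n(\ff))\in L^p$ for all $p>\varrho$.

Cubic averages arise in the study of the more singular multiple averages
\[\frac1n\sum_{k=0}^{n-1}f_1(T_1^kx)\cdots f_d(T_d^kx).\]
For these, $L^2$ norm-variation estimates are known for $\varrho\ge2$ when $d=2$ \cite{DKST}, for $\varrho>4$ when $d=3$ \cite{DST26}, and for $\varrho>2^{d-1}$ in general \cite{vD}.

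We deduce the ergodic estimates from estimates on $\Z^d$. For $x,y\in\Z^d$ and $j\in Q_0$ put $[x,y]_j=x+j\odot(y-x)$. This point has $l$-th coordinate $x_l$ if $j_l=0$ and $y_l$ if $j_l=1$. Intervals consist of integers, $\E$ denotes the average over a finite set, and $\|\cdot\|_p$ is the norm of $\ell^p(\Z^d)$. For finitely supported $f_j:\Z^d\to\R$ define
\[A_n(x)=A_n(\ff)(x)=\E_{y\in x+[0,n)^d}\prod_{j\in Q}f_j([x,y]_j).\]
We reserve the notation
\[\sigma=2^{d-1},\qquad q=\frac{2^d}{2^d-1},\qquad u=\max_{j\in Q}|f_j|^\sigma,\qquad \cE=\sum_{x\in\Z^d}\min\{u(x),u(x)^2\}.\]

\begin{theorem}\label{thm:Z}
There is a constant $C$, depending only on $d$, such that the following holds for all finitely supported $f_j:\Z^d\to\R$.

\textup{(a)} There is a set $\Omega\subset\Z^d$ with $|\Omega|\le C\cE$, empty if $u\le1$, such that $\sup_n|A_n|\le1$ outside $\Omega$ and, for every $\lambda>0$,
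\[\sum_{x\notin\Omega}\lambda^2N_\lambda(A_n(x))\le C\cE.\]

\textup{(b)} If $u\le1$, then for all positive integers $n_0<\dots<n_I$,
\[\sum_{i=1}^I\Big\|\max_{n_{i-1}\le n\le n_i}|A_n-A_{n_{i-1}}|\Big\|_2^2\le C\cE.\]

\textup{(c)} For $\varrho>2$ we have $\|V^\varrho(A_n)\|_q\le C_\varrho\prod_{j\in Q}\|f_j\|_{2^d}$, where $C_\varrho$ depends only on $d$ and $\varrho$.
\end{theorem}

Section \ref{sec:Z} proves Theorem \ref{thm:Z}. As in \cite{JKRW,JSW}, a square function controls both the short variation and the difference between $A_n$ and a dyadic model. For the model we use the telescoping and Cauchy--Schwarz technique of Kova\v c \cite{K11,K12}, which was extended to hypergraphs by Stip\v ci\'c \cite{St} and to continuous cubical forms in \cite{DT,DST22}. We apply it with a dual function that changes with the scale, and pay for each change with a maximal function. To our knowledge this idea originates in the recent work of OpenAI on the triangular Hilbert transform \cite{OA1,OA2}, although no result of those papers is used here. In our setting the total payment is at most a multiple of the jump count or oscillation being estimated, and it appears under a square root. It can therefore be absorbed, which gives the exponent $2$.

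In Section \ref{sec:erg} we transfer the estimates to arbitrary systems by Calder\'on's principle \cite{C} and give the examples showing sharpness.

\section{Proof of Theorem \ref{thm:Z} using dyadic telescoping}\label{sec:Z}

In this section $C$ depends only on $d$ and may vary between occurrences. We assume that $u$ is not identically zero. A \emph{box} is a product of $d$ finite intervals, and $\av F_R=\E_{x\in R}F(x)$. A box is \emph{balanced} if those of its side lengths that exceed $1$ are within a factor $2$ of each other. Let $\cM F(x)$ be the supremum of $\av{|F|}_R$ over balanced boxes $R\ni x$. This operator is dominated by a sum of Hardy--Littlewood maximal operators acting in subsets of the variables, so it is of weak type $(1,1)$ and bounded on $\ell^2$.

We use Finner's form of H\"older's inequality \cite{F}: if finitely many functions $G_i\ge0$ are defined on a finite product of probability spaces, and each coordinate is a variable of at most $a\ge1$ of them, then $\E\prod_iG_i\le\prod_i(\E G_i^a)^{1/a}$. Each of the variables $x_l,y_l$ occurs in exactly $\sigma$ of the points $[x,y]_j$. Hence, if $R\ni x$ is balanced,
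\begin{equation}\label{finner1}
\E_{y\in R}\prod_{j\in Q}|F_j([x,y]_j)|\le\prod_{j\in Q}\cM(|F_j|^\sigma)(x)^{1/\sigma},
\end{equation}
and for any box $R$,
\begin{equation}\label{finner2}
\E_{x,y\in R}\prod_{j\in Q_0}|F_j([x,y]_j)|\le\av u_R^2\qquad\text{if all }|F_j|^\sigma\le u.
\end{equation}

A point $\omega\in\Z^d$ determines a \emph{grid}, whose boxes are the products of intervals $\omega_l+[2^{k_l}a_l,2^{k_l}(a_l+1))$ with integers $k_l\ge0$ and $a_l$. Given a grid, a direction $1\le l\le d$, and an integer $m\ge0$, the \emph{$(l,m)$-chain} is the following sequence of partitions $\cP_0,\cP_1,\dots$ of $\Z^d$ into grid boxes. The boxes of $\cP_0$ have side length $1$ in direction $l$ and $2^m$ in the other directions. We pass from $\cP_{t-1}$ to $\cP_t$ by doubling one side length, taking the directions cyclically in the order $l+1,\dots,d,1,\dots,l$. Thus for $t\ge1$ each $R\in\cP_t$ has two children $R_+,R_-\in\cP_{t-1}$, obtained by halving it in a direction $l(R)$. The boxes of $\cP_{dk}$ have side length $2^k$ in direction $l$ and $2^{k+m}$ in the others, and they satisfy $l(R)=l$ when $k\ge1$.

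Call a box $R$ \emph{$(l,m)$-heavy} if it is a translate of a box of the $(l,m)$-chain and $\av u_R>2^{m/2}$. Let $\Omega_{l,m}$ be the union of these boxes, which does not depend on the grid, and put
\[\Omega=\{\cM u>1\}\cup\bigcup_{l,m}\Omega_{l,m}.\]
The function $\tilde u=u\one_{\{u>1/2\}}$ has sum at most $2\cE$, and its average on a heavy box is at least $2^{m/2}/2$. The shapes in a chain are nested, so the Vitali covering argument gives
\begin{equation}\label{omega}
|\Omega_{l,m}|\le C2^{-m/2}\cE.
\end{equation}
Since also $\{\cM u>1\}\subset\{\cM\tilde u>1/2\}$, we have $|\Omega|\le C\cE$. The set $\Omega$ is empty if $u\le1$, and $|A_n|\le1$ outside $\Omega$ by \eqref{finner1}.

The \emph{standard chain} is the one with $\omega=0$, $l=d$, $m=0$. Its boxes are balanced. With $R_t(x)$ denoting its box in $\cP_t$ that contains $x$, define
\[D_t(x)=\E_{y\in R_t(x)}\prod_{j\in Q}f_j([x,y]_j),\qquad t\ge0.\]
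Each $D_t$ is finitely supported, and $|D_t|\le1$ outside $\Omega$. We will prove three long variation estimates:
\begin{equation}\label{long1}
\sum_{x\notin\Omega}\lambda^2N_\lambda(D_t(x))\le C\cE\qquad\text{for }\lambda>0,
\end{equation}
\begin{equation}\label{long2}
\sum_{i=1}^I\Big\|\max_{t_{i-1}\le t\le t_i}|D_t-D_{t_{i-1}}|\Big\|_2^2\le C\cE\qquad\text{if }u\le1,\ 0\le t_0\le\dots\le t_I,
\end{equation}
\begin{equation}\label{long3}
\|V^\varrho(D_t)\|_q\le C_\varrho\qquad\text{if }\varrho>2\text{ and all }\|f_j\|_{2^d}=1.
\end{equation}
Next, put
\[S_k=|A_{2^k}-D_{dk}|+V^2(A_n:2^k\le n\le2^{k+1}),\qquad S=\Big(\sum_{k\ge0}S_k^2\Big)^{1/2},\]
and $w=(\cM u)^{1-1/\sigma}$. The short variation estimate is
\begin{equation}\label{short}
\sum_{x\notin\Omega}\frac{S(x)^2}{w(x)^2}\le C\cE.
\end{equation}

These four estimates imply Theorem \ref{thm:Z}. Indeed, write $A_n=D_{dk}+r_n$ for $2^k\le n<2^{k+1}$, so that $|r_n|\le S_k$. Along an increasing sequence of indices, the squared increments of $r_n$ within the $k$-th block sum to at most $S_k^2$. An increment from block $k$ to block $k'$ has square at most $2S_k^2+2S_{k'}^2$, and each block takes part in at most two such increments. Thus $V^2(r_n)^2\le5S^2$. Since $w\le1$ outside $\Omega$ and
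\[\lambda^2N_\lambda(A_n)\le\lambda^2N_{\lambda/2}(D_t)+4V^2(r_n)^2,\]
part (a) follows from \eqref{long1} and \eqref{short}. Part (b) follows in the same way from \eqref{long2}, with $t_i=d\lfloor\log_2n_i\rfloor$. For (c), normalize $\|f_j\|_{2^d}=1$. Then $u\le1$, $\Omega=\emptyset$, and $\cE=\|u\|_2^2\le2^d$. As $1/q=1/2+(1-1/\sigma)/2$, H\"older's inequality gives
\[\|S\|_q\le\|S/w\|_2\,\|\cM u\|_2^{1-1/\sigma}\le C,\]
and (c) follows from \eqref{long3}.

Both the long and the short estimates rest on the next two lemmas. For a box $R$ of a chain and a tuple $\FF=(F_j)_{j\in Q_0}$ of real functions, put
\[\Lambda_R(\FF)=|R|\,\E_{x,y\in R}\prod_{j\in Q_0}F_j([x,y]_j).\]
If $R$ has children, let $h_R=\one_{R_+}-\one_{R_-}$ and
\[\Delta_R(\FF)=|R|\,\E_{x,y\in R}\,h_R(x)h_R(y)\prod_{j\in Q_0}F_j([x,y]_j).\]
Since $1+h_R(x)h_R(y)$ is $2$ when $x,y$ lie in the same child and $0$ otherwise,
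\begin{equation}\label{tele}
\Delta_R(\FF)=\Lambda_{R_+}(\FF)+\Lambda_{R_-}(\FF)-\Lambda_R(\FF).
\end{equation}

A \emph{face} $\pi$ of $Q_0$ is a subset obtained by fixing the values of some coordinates, possibly none or all. Let $\pi(j)\in\pi$ be the result of replacing those coordinates of $j$ by their fixed values, and let $\FF^\pi=(F_{\pi(j)})_{j\in Q_0}$. This tuple involves only the functions indexed by $\pi$, so $\ff^\pi$ is defined when $0\notin\pi$. We write $[l,b]$ for the face $\{j:j_l=b\}$.

Let $l=l(R)$. Once the variables other than $x_l,y_l$ are fixed, the average in $\Delta_R(\FF^\pi)$ is the product of
\[\E_{x_l}\,h_R(x)\prod_{j:\,j_l=0}F_{\pi(j)}([x,y]_j)\quad\text{and}\quad\E_{y_l}\,h_R(y)\prod_{j:\,j_l=1}F_{\pi(j)}([x,y]_j).\]
If $\pi$ fixes the coordinate $l$, these factors are equal, and so $\Delta_R(\FF^\pi)\ge0$. Otherwise the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
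|\Delta_R(\FF^\pi)|\le\Delta_R(\FF^{\pi\cap[l,0]})^{1/2}\,\Delta_R(\FF^{\pi\cap[l,1]})^{1/2}.
\end{equation}

\begin{lemma}\label{lem:sym}
Let $\cT$ be a finite set of boxes from $\bigcup_{t\ge1}\cP_t$, and let a tuple $\FF_R$ be given for each $R\in\cT$. Put
\[B_\pi=\sum_{R\in\cT}\Delta_R(\FF_R^\pi),\qquad B^*_\pi=\sum_{R\in\cT}|\Delta_R(\FF_R^\pi)|.\]
Then $B^*_\pi\le C\max_{\pi'\subset\pi}|B_{\pi'}|$, where $\pi'$ runs over the faces contained in $\pi$.
\end{lemma}

\begin{proof}
A term of $B_\pi$ can be negative only if $\pi$ does not fix $l(R)$. By \eqref{cs} and the arithmetic-geometric mean inequality,
\[B^*_\pi\le B_\pi+\sum_{l\text{ not fixed by }\pi}\big(B^*_{\pi\cap[l,0]}+B^*_{\pi\cap[l,1]}\big).\]
The claim follows by induction on the dimension of $\pi$, the last sum being empty in dimension zero.
\end{proof}

\begin{lemma}\label{lem:tree}
For every grid, all $l,m$, and every face $\pi$ with $0\notin\pi$,
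\[\sum_{R\not\subset\Omega_{l,m}}|\Delta_R(\ff^\pi)|\le C2^{m/2}\cE,\]
where $R$ runs over the boxes of the $(l,m)$-chain that have children.
\end{lemma}

\begin{proof}
Fix $t^*\ge1$. Let $\cT$ consist of the boxes in $\cP_1\cup\dots\cup\cP_{t^*}$ that meet the support of $u$ and are not contained in $\Omega_{l,m}$. By Lemma \ref{lem:sym} it suffices to show $|B_\pi|\le C2^{m/2}\cE$ for all faces $\pi$ not containing $0$, uniformly in $t^*$.

Let $\mathcal L$ be the set of those children of members of $\cT$ that are not in $\cT$. Since $\cT$ is closed under taking parents up to level $t^*$, the boxes in $\mathcal L$ are disjoint, and \eqref{tele} gives
\[B_\pi=\sum_{R\in\mathcal L}\Lambda_R(\ff^\pi)-\sum_{R\in\cT\cap\cP_{t^*}}\Lambda_R(\ff^\pi).\]
No member of $\cT$ is heavy, so $\av u_R\le2\cdot2^{m/2}$ for each box in these sums. By \eqref{finner2},
\[\frac{|\Lambda_R(\ff^\pi)|}{|R|}\le2\av{u\one_{\{u\le1\}}}_R^2+2\av{u\one_{\{u>1\}}}_R^2\le4\cdot2^{m/2}\av{\min\{u,u^2\}}_R.\]
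It remains to sum over the two disjoint families.
\end{proof}

\subsection{Long variation: estimates \texorpdfstring{\eqref{long1}--\eqref{long3}}{}}
Here we use the standard chain. Call a sequence $g=(g_t)_{t\ge0}$ of real functions on $\Z^d$ \emph{admissible} if $(t,x)\mapsto g_t(x)$ is finitely supported, $g_0=0$, and every $g_t$ vanishes on $\Omega$. Let $\FF_t$ be the tuple with $g_t$ in position $0$ and $f_j$ in position $j\in Q$. Define
\[B_\pi(g)=\sum_{t\ge1}\sum_{R\in\cP_t}\Delta_R(\FF_t^\pi),\qquad\beta(g)=\max_{\pi:\ 0\in\pi\ne Q_0}|B_\pi(g)|.\]

\begin{lemma}\label{lem:dual}
For every admissible $g$,
\[\Big|\sum_{t\ge1}\sum_xg_t(x)\big(D_{t-1}(x)-D_t(x)\big)\Big|\le C\cE^{1/2}\big(\cE+\beta(g)\big)^{1/2}.\]
\end{lemma}

\begin{proof}
Let $\cT$ consist of the boxes $R\in\cP_t$, $t\ge1$, on which $g_t$ is not identically zero, and put $\FF_R=\FF_t$. In the notation of Lemma \ref{lem:sym} we have $B_\pi=B_\pi(g)$ if $0\in\pi$. No member of $\cT$ lies in $\Omega$, so Lemma \ref{lem:tree} gives $|B_\pi|\le B^*_\pi\le C\cE$ if $0\notin\pi$. Hence, by Lemma \ref{lem:sym},
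\[B^*_{[l,0]}\le C(\cE+\beta(g)),\qquad B^*_{[l,1]}\le C\cE.\]
By \eqref{tele}, the sum in the statement equals $\sum_{R\in\cT}\Delta_R(\FF_R)$. Grouping the boxes according to $l(R)$ and applying \eqref{cs} and the Cauchy--Schwarz inequality, we bound its absolute value by $\sum_l(B^*_{[l,0]}B^*_{[l,1]})^{1/2}$.
\end{proof}

The next lemma bounds $\beta(g)$ in terms of
\[\var g(x)=\sum_{t\ge0}|g_{t+1}(x)-g_t(x)|.\]

\begin{lemma}\label{lem:cost}
Let $g$ be admissible, and let $G$ be a function with $|g_t|\le G$ for all $t$. Then
\begin{equation}\label{cost1}
\beta(g)\le C\sum_x\var g(x)\,\max\{\cM(G^\sigma)(x),\cM u(x)\}^{(2^d-1)/\sigma}.
\end{equation}
If $G\le2$ and $u\le1$, then also
\begin{equation}\label{cost2}
\beta(g)\le C\sum_x\var g(x)\,\cM G(x).
\end{equation}
\end{lemma}

\begin{proof}
Let $0\in\pi\ne Q_0$ and put
\[L_t(\FF)=\sum_{R\in\cP_t}\Lambda_R(\FF)=\sum_xF_0(x)\,\E_{y\in R_t(x)}\prod_{j\in Q}F_j([x,y]_j).\]
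By \eqref{tele} and summation by parts, using $g_0=0$,
\[B_\pi(g)=\sum_{t\ge1}\big(L_{t-1}(\FF_t^\pi)-L_t(\FF_t^\pi)\big)=\sum_{t\ge0}\big(L_t(\FF_{t+1}^\pi)-L_t(\FF_t^\pi)\big).\]
The tuple $\FF_t^\pi$ has $g_t$ in the positions $j$ with $\pi(j)=0$. These positions form a subgroup of $Q_0=(\Z/2\Z)^d$, which contains the unit vector $e_l$ for each coordinate $l$ fixed by $\pi$. Replace $g_t$ by $g_{t+1}$ one position at a time. This writes the $t$-th difference as a sum of at most $2^d$ terms $L_t(\FF)$, each having $g_{t+1}-g_t$ in one position $j$ of the subgroup, and $g_t$ or $g_{t+1}$ in its other positions.

Interchanging $x_l$ and $y_l$ for all $l$ with $j_l=1$ shows that $L_t$ is unchanged when the positions are translated by $j$. So we may assume that $F_0=g_{t+1}-g_t$. Every other entry is then some $f_{j'}$ or is bounded by $G$, and \eqref{finner1} gives \eqref{cost1}. Moreover, $|F_{e_l}|\le G$ for some $l$. If $G\le2$ and $u\le1$, we bound the remaining entries by $2$ and use $\E_{y\in R_t(x)}G([x,y]_{e_l})\le\cM G(x)$ to get \eqref{cost2}.
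\end{proof}

In the proofs of \eqref{long1} and \eqref{long3} we restrict $t$ to an interval $[0,t^*]$. The bounds will not depend on $t^*$, so the restriction can be removed by monotone convergence.

\begin{proof}[Proof of \eqref{long1}]
We may assume $\lambda<2$, since $|D_t|\le1$ outside $\Omega$. For $x\notin\Omega$ choose $N(x)=N_\lambda(D_t(x))$ pairs $a_1<b_1\le a_2<b_2\le\cdots$ with $|D_{a_i}(x)-D_{b_i}(x)|>\lambda$, and set
\[g_t(x)=\sgn\big(D_{a_i}(x)-D_{b_i}(x)\big)\qquad\text{for }a_i<t\le b_i.\]
Set $g_t(x)=0$ in all other cases. Then $g$ is admissible, $\var g\le2N$ outside $\Omega$, and $\mathcal N=\sum_{x\notin\Omega}N(x)$ is finite. Since $\cM u\le1$ outside $\Omega$, the bound \eqref{cost1} with $G=1$ gives $\beta(g)\le C\mathcal N$. The sum in Lemma \ref{lem:dual} is at least $\lambda\mathcal N$, so
\[\lambda\mathcal N\le C\cE^{1/2}(\cE+\mathcal N)^{1/2}.\]
If $\mathcal N\ge\cE$, this gives $\lambda^2\mathcal N\le C\cE$. Otherwise $\lambda^2\mathcal N\le4\cE$.
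\end{proof}

\begin{proof}[Proof of \eqref{long2}]
Let $\tau_i(x)\in[t_{i-1},t_i]$ attain the $i$-th maximum, and put
\[\gamma_i(x)=D_{t_{i-1}}(x)-D_{\tau_i(x)}(x),\qquad g^i_t(x)=\gamma_i(x)\one_{\{t_{i-1}<t\le\tau_i(x)\}}.\]
As $\Omega=\emptyset$, the sequences $g^i$ and $g=\sum_ig^i$ are admissible. We have $|\gamma_i|\le2$ and $\var g^i\le2|\gamma_i|$, so \eqref{cost2} yields
\[\beta(g^i)\le C\sum_x|\gamma_i(x)|\,\cM\gamma_i(x)\le C\|\gamma_i\|_2^2.\]
For each $t$ at most one of the functions $g^i_t$ is nonzero, and therefore $B_\pi(g)=\sum_iB_\pi(g^i)$ whenever $0\in\pi$. Thus $\beta(g)\le C\mathcal O$, where $\mathcal O=\sum_i\|\gamma_i\|_2^2<\infty$. The sum in Lemma \ref{lem:dual} equals $\mathcal O$. Hence $\mathcal O\le C\cE^{1/2}(\cE+\mathcal O)^{1/2}$, which implies $\mathcal O\le C\cE$.
\end{proof}

\begin{proof}[Proof of \eqref{long3}]
Recall that here $\Omega=\emptyset$ and $\cE=\|u\|_2^2\le2^d$. For $I\ge1$ let
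\[W_I(x)=\max_{a_1\le b_1\le\dots\le a_I\le b_I}\ \sum_{i=1}^I|D_{a_i}(x)-D_{b_i}(x)|.\]
Choose a finitely supported $G\ge0$ with $\|G\|_{2^d}=1$ and $\sum_xG(x)W_I(x)=\|W_I\|_q$. Using maximizing indices at each $x$, put $g_t=G\sgn(D_{a_i}-D_{b_i})$ for $a_i<t\le b_i$, and $g_t=0$ otherwise. Then $\var g\le2IG$. By \eqref{cost1}, H\"older's inequality, and the $\ell^2$ bound for $\cM$, we get $\beta(g)\le CI$. Lemma \ref{lem:dual} now gives $\|W_I\|_q\le CI^{1/2}$.

Along any increasing sequence of indices, the $i$-th largest increment of $D_t(x)$ is at most $2^{-m}W_{2^m}(x)$ when $2^m\le i<2^{m+1}$. Therefore
\[\|V^\varrho(D_t)\|_q\le\sum_{m\ge0}2^{m/\varrho-m}\|W_{2^m}\|_q\le C\sum_{m\ge0}2^{m(1/\varrho-1/2)},\]
and the series converges for $\varrho>2$.
\end{proof}

\subsection{Short variation: estimate \texorpdfstring{\eqref{short}}{}}
We begin in one dimension. Let $Y$ be an interval whose length is a power of $2$. Its \emph{dyadic subintervals} are $Y$ itself and those obtained by repeated halving. For such an interval $J$ define $m_J$ by $|J|=2^{-m_J}|Y|$. If $|J|\ge2$, let $h_J$ be $1$ on one half of $J$, $-1$ on the other, and $0$ elsewhere. For $\varphi:Y\to\R$ put
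\[v_Y(\varphi)=\frac1{|Y|}\sup\Big(\sum_i\Big|\sum_{z\in H_i}\big(\varphi(z)-\av\varphi_Y\big)\Big|^2\Big)^{1/2},\]
the supremum being over families of disjoint intervals $H_i\subset Y$.

\begin{lemma}\label{lem:1d}
\textup{(a)} Let $|Y|=2^{k+3}$. If $H,\tilde H\subset Y$ are intervals of length at least $2^k$, then $|\av\varphi_H-\av\varphi_{\tilde H}|\le16v_Y(\varphi)$. If $[z,z+2^{k+1})\subset Y$, then
\[V^2\big(\av\varphi_{[z,z+n)}:2^k\le n\le2^{k+1}\big)\le16v_Y(\varphi).\]

\textup{(b)} Let $\mathcal S$ be a family of disjoint dyadic subintervals of $Y$. Let $\mathcal G$ consist of the dyadic subintervals of length at least $2$ that lie in no member of $\mathcal S$. Then
\[v_Y(\varphi)^2\le C\sum_{J\in\mathcal G}(1+m_J)^24^{-m_J}\av{h_J\varphi}_J^2+C\sum_{J\in\mathcal S}4^{-m_J}\av{|\varphi|}_J^2.\]
\end{lemma}

\begin{proof}
(a) We may assume $\av\varphi_Y=0$. Then $|\av\varphi_H|\le8v_Y(\varphi)$, which gives the first claim. For $a_n=\av\varphi_{[z,z+n)}$ and $n<n'$ we have
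\[a_{n'}-a_n=\frac1{n'}\sum_{z'\in[z+n,z+n')}\varphi(z')-\frac{n'-n}{n'}\,a_n.\]
Along an increasing sequence in $[2^k,2^{k+1}]$, each of the two terms has $\ell^2$ norm at most $8v_Y(\varphi)$.

(b) Suppose that $b=\sum_Jb_J$, where the functions $b_J$ have sum zero and are supported on disjoint intervals $J$. At most two of them contribute to the sum of $b$ over an interval $H_i$, so
\[\sum_i\Big|\sum_{z\in H_i}b(z)\Big|^2\le2\sum_J\sum_i\Big(\sum_{z\in H_i}|b_J(z)|\Big)^2\le2\sum_J\|b_J\|_{\ell^1}^2.\]
The Haar expansion of $\varphi$ can be written as
\[\varphi-\av\varphi_Y=\sum_{m\ge0}\ \sum_{J\in\mathcal G,\ m_J=m}\av{h_J\varphi}_Jh_J+\sum_{J\in\mathcal S}(\varphi-\av\varphi_J)\one_J.\]
Apply the preceding bound to the last sum and to the inner sum for each $m$. The triangle inequality, followed by the Cauchy--Schwarz inequality in $m$, completes the proof.
\end{proof}

When a direction $l$ is fixed, a prime denotes omission of the $l$-th coordinate of a point or the $l$-th side of a box. For $d=1$ the primed variables are absent. The function
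\[\varphi^l_{x',y'}(y_l)=\prod_{j:\,j_l=1}f_j([x,y]_j)\]
does not depend on $x_l$.

\begin{lemma}\label{lem:cubes}
For every grid and every direction $l$,
\[\sum_{P\not\subset\Omega}|P|\,\E_{x',y'\in P'}\,v_{P_l}(\varphi^l_{x',y'})^2\le C\cE,\]
where $P=P_1\times\dots\times P_d$ runs over the cubes of the grid.
\end{lemma}

\begin{proof}
Fix $P\not\subset\Omega$. For a dyadic subinterval $J\subset P_l$, let $R_J$ be the box obtained from $P$ by replacing $P_l$ with $J$. It belongs to the $(l,m_J)$-chain, and $|R_J|=2^{-m_J}|P|$. By the definition of $\Delta_R$ and by \eqref{finner2},
\begin{align*}
|R_J|\,\E_{x',y'\in P'}\av{h_J\varphi^l_{x',y'}}_J^2&=\Delta_{R_J}(\ff^{[l,1]})\le|R_J|\av u_{R_J}^2\qquad(|J|\ge2),\\
\E_{x',y'\in P'}\av{|\varphi^l_{x',y'}|}_J^2&\le\av u_{R_J}^2.
\end{align*}

Let $\mathcal S$ consist of the maximal $J$ for which $R_J$ is $(l,m_J)$-heavy, and let $\mathcal G$ be as in Lemma \ref{lem:1d}(b). Since $P\not\subset\Omega_{l,0}$, we have $P_l\notin\mathcal S$. By maximality, $\av u_{R_J}\le2\cdot2^{m_J/2}$ for every $J\in\mathcal S\cup\mathcal G$. We apply Lemma \ref{lem:1d}(b), and use this last bound whenever $R_J\subset\Omega_{l,m_J}$, which includes all $J\in\mathcal S$. The term of the sum indexed by $P$ is then at most
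\begin{equation}\label{twosums}
C\sum_{m\ge0}(1+m)^22^{-m}\bigg(\sum_{\substack{m_J=m,\ |J|\ge2\\R_J\not\subset\Omega_{l,m}}}\Delta_{R_J}(\ff^{[l,1]})+2^m\sum_{\substack{m_J=m\\R_J\subset\Omega_{l,m}}}|R_J|\bigg).
\end{equation}

Now fix $m$ and sum over $P\not\subset\Omega$. The box $R_J$ determines $P$ and $J$, so by Lemma \ref{lem:tree} the first inner sum contributes at most $C2^{m/2}\cE$.

Consider the boxes in the second inner sum. Those arising from cubes of the same size are disjoint. Suppose two of them, $R$ and $\tilde R$, intersect and arise from cubes $P$ and $\tilde P$ of side lengths $2^K$ and $2^{\tilde K}$, with $\tilde K\ge K+m$. Then $\tilde R$ is a grid box that meets $P$ and has all side lengths at least $2^K$. Hence $P\subset\tilde R\subset\Omega$, a contradiction. So each point lies in at most $m$ of these boxes, and by \eqref{omega} their total size is at most $Cm2^{-m/2}\cE$. The sum of \eqref{twosums} over $P$ is therefore at most $C\sum_m(1+m)^32^{-m/2}\cE\le C\cE$.
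\end{proof}

\begin{proof}[Proof of \eqref{short}]
Fix $x$ and $k$, and suppose that a cube $P$ of side length $2^{k+3}$ satisfies
\begin{equation}\label{inside}
x+(-2^{k+1},2^{k+1})^d\subset P.
\end{equation}
Each average occurring in $S_k(x)$ is the average of $\Phi(y)=\prod_{j\in Q}f_j([x,y]_j)$ over a box in $P$ with side lengths at least $2^k$. For each $l$ we can factor
\[\Phi(y)=U^l(y')\,\varphi^l_{x',y'}(y_l),\qquad U^l(y')=\prod_{j\in Q:\,j_l=0}f_j([x,y]_j).\]
Given two such boxes $H,\tilde H$, pass from one to the other by changing one side at a time. Dominate the uniform measure on each of the other sides by $8$ times the uniform measure on the corresponding side of $P$. This gives
\[|\av\Phi_H-\av\Phi_{\tilde H}|\le8^{d-1}\sum_{l=1}^d\E_{y'\in P'}|U^l(y')|\,\big|\av{\varphi^l_{x',y'}}_{H_l}-\av{\varphi^l_{x',y'}}_{\tilde H_l}\big|.\]
By Minkowski's inequality and Lemma \ref{lem:1d}(a),
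\[S_k(x)\le C\sum_{l=1}^d\E_{y'\in P'}|U^l(y')|\,v_{P_l}(\varphi^l_{x',y'}).\]
The product $U^l$ has $\sigma-1$ factors, and each coordinate of $y'$ occurs in $\sigma/2$ of them. Finner's inequality, applied to their squares, gives $\E_{y'\in P'}U^l(y')^2\le w(x)^2$. For $d=1$ both sides equal $1$. Thus, by the Cauchy--Schwarz inequality,
\begin{equation}\label{Sk}
\frac{S_k(x)^2}{w(x)^2}\le C\sum_{l=1}^d\E_{y'\in P'}\,v_{P_l}(\varphi^l_{x',y'})^2.
\end{equation}

Fix $k^*$ and choose the grid at random, with $\omega$ uniform in $[0,2^{k^*+3})^d$. For each $x$ and $k\le k^*$, the grid cube $P\ni x$ of side length $2^{k+3}$ satisfies \eqref{inside} with probability at least $2^{-d}$. So \eqref{Sk} holds, with a larger constant, when its right-hand side is taken at this cube and averaged over $\omega$. We sum over $x\notin\Omega$ and $k\le k^*$, apply Lemma \ref{lem:cubes} to each grid, and let $k^*\to\infty$.
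\end{proof}

\section{Ergodic averages: Proof of Theorems \ref{thm:norm} and \ref{thm:point} using Theorem \ref{thm:Z}}\label{sec:erg}

\subsection{The estimates}
Constants may now also depend on the exponents. By multilinearity and the inequality $N_\lambda(a_n+b_n)\le N_{\lambda/2}(a_n)+N_{\lambda/2}(b_n)$, it is enough to treat real functions.

If $|a_n|\le1$, sorting the increments by size gives
\[V^\varrho(a_n)^\varrho\le\sum_{m\ge0}2^{(1-m)\varrho}N_{2^{-m}}(a_n).\]
For $\varrho>2$, Theorem \ref{thm:Z}(a) therefore implies
\begin{equation}\label{Vr}
\sum_{x\notin\Omega}V^\varrho(A_n(x))^\varrho\le C\cE.
\end{equation}
Let $\mathcal J$ stand for either $V^\varrho$ or $\lambda N_\lambda^{1/2}$, and put $\psi(z)=\min\{|z|^\sigma,|z|^{2\sigma}\}$. By Chebyshev's inequality and $|\Omega|\le C\cE$,
\begin{equation}\label{level}
|\{x:\mathcal J(A_n(x))>1\}|\le C\cE\le C\sum_{j\in Q}\sum_x\psi(f_j(x)),
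\end{equation}
uniformly in $\lambda$. Also, Theorem \ref{thm:Z}(c) and the arithmetic-geometric mean inequality give
\begin{equation}\label{top}
\|V^\varrho(A_n)\|_q^q\le C\sum_{j\in Q}\|f_j\|_{2^d}^{2^d}.
\end{equation}

Now let $\ff$ be a tuple on a system. For $x\in X$ and $L\ge1$, define $f_j^x(k)=f_j(T^kx)$ for $k\in[0,2L)^d$, and $f_j^x(k)=0$ elsewhere on $\Z^d$. Then $A_n(\ff^x)(k)=M_n(\ff)(T^kx)$ for $k\in[0,L)^d$ and $n\le L$. Since the maps preserve $\mu$, every Borel function $\Gamma\ge0$ on $\R^L$ satisfies
\[\int_X\Gamma\big((M_n(\ff))_{n\le L}\big)\,d\mu\le L^{-d}\int_X\sum_{k\in\Z^d}\Gamma\big((A_n(\ff^x)(k))_{n\le L}\big)\,d\mu(x).\]
Moreover,
\[\int_X\sum_k\psi(f_j^x(k))\,d\mu(x)=(2L)^d\int_X\psi(f_j)\,d\mu,\]
and likewise with $|z|^{2^d}$ in place of $\psi(z)$. Letting $L\to\infty$ and using monotone convergence, we can thus transfer each of the discrete estimates to $X$.

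If $|f_j|\le1$, the exceptional sets are empty. Theorem \ref{thm:Z}(a) and \eqref{Vr} then give Theorem \ref{thm:point}(a), and Theorem \ref{thm:Z}(b) gives \eqref{normvar} for $p=\varrho=2$. The general case of \eqref{normvar} follows, because
\[\|F\|_{L^p(X)}^\varrho\le\|F\|_{L^\varrho(X)}^\varrho\le2^{\varrho-2}\|F\|_{L^2(X)}^2\]
whenever $|F|\le2$ and $\varrho\ge\max\{2,p\}$.

For Theorem \ref{thm:point}(b), normalize $\|f_j\|_{L^{p_j}(X)}=1$. The strong bound for $p_j=2^d$ is the transferred form of \eqref{top}. For $\alpha>0$, apply the transferred form of \eqref{level} to the functions $\alpha^{-p/p_j}f_j$, with $\lambda/\alpha$ in place of $\lambda$. This gives
\begin{equation}\label{dist}
\mu\{\mathcal J(M_n(\ff))>\alpha\}\le C\sum_{j\in Q}\int_X\psi(\alpha^{-p/p_j}f_j)\,d\mu.
\end{equation}
If $\sigma\le p_j\le2\sigma$, then $\psi(z)\le|z|^{p_j}$, so the right-hand side is at most $C\alpha^{-p}$. This is \eqref{weak}. If $\sigma<p_j<2\sigma$, then
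\[\int_0^\infty\psi(\alpha^{-p/p_j}z)\,\alpha^{p-1}\,d\alpha=\frac{p_j}p\,|z|^{p_j}\int_0^\infty\psi(s)s^{-p_j-1}\,ds\le C|z|^{p_j}.\]
Integrating \eqref{dist} against $\alpha^{p-1}\,d\alpha$ yields the $L^p$ bounds.

\subsection{Sharpness}
In all the examples $T_2,\dots,T_d$ are the identity.

First we simulate martingales. Let $X=\Z/L^K\Z$ with uniform measure, where $L$ is even, and let $T_1x=x+1$. Write $x=\sum_{i=1}^Kx_iL^{i-1}$ in base $L$. Put $\varepsilon_i(x)=1$ if $x_i<L/2$ and $\varepsilon_i(x)=-1$ otherwise. These are independent uniform signs. Let $f_{e_1}=f$ be a function of the signs, let all other $f_j$ equal $1$, and let $f^{(k)}$ be the conditional expectation of $f$ given $\varepsilon_{k+1},\dots,\varepsilon_K$.

Suppose that no digit of $x$ equals $L/2-1$ or $L-1$. Along $x,\dots,x+L^k-1$ the lowest $k$ digits take every combination of values once, while $\varepsilon_{k+1},\dots,\varepsilon_K$ stay fixed. Hence $M_{L^k}(\ff)=f^{(k)}$ for all $0\le k\le K$, outside a set of measure at most $2K/L$. Letting $L\to\infty$, we see that it suffices to find counterexamples among the sequences $(f^{(k)})$.

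Take
\[f=e^{-1/2}\prod_{i=1}^K(1+\mathrm iK^{-1/2}\varepsilon_i).\]
Then $|f|\le1$ and $|f^{(k-1)}-f^{(k)}|\ge(eK)^{-1/2}$ for $1\le k\le K$. Letting $K\to\infty$ shows that $\varrho\ge2$ is necessary in Theorem \ref{thm:norm}.

The same example excludes $\varrho=2$ in Theorem \ref{thm:point}. By the central limit theorem, the finite-dimensional distributions of $(f^{(K-\lfloor tK\rfloor)})_{0\le t\le1}$ converge to those of $\exp((t-1)/2+\mathrm i\mathsf B_t)$, where $\mathsf B$ is a Brownian motion. Almost surely $\mathsf B$ has infinite $2$-variation on $[0,1]$, the supremum being over all partitions \cite{Ta}. So does the limit process, since the argument of a nonzero complex number is locally Lipschitz. Testing on finer and finer finite sets of times, we find that $V^2(f^{(k)})\to\infty$ in probability as $K\to\infty$.

Next let $I=2^a$ and $K=I+a$. Let $\kappa$ be a function of $\varepsilon_{I+1},\dots,\varepsilon_K$ that is uniformly distributed on $\{1,\dots,I\}$, and take $f=\varepsilon_\kappa$. Then $|f^{(k-1)}-f^{(k)}|=\one_{\{\kappa=k\}}$ for $1\le k\le I$, so
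\[\sum_{k=1}^I\|f^{(k-1)}-f^{(k)}\|_{L^p}^\varrho=I^{1-\varrho/p}.\]
Thus $\varrho\ge p$ is also necessary, which completes the proof of Theorem \ref{thm:norm}.

Finally, let all $f_j$ equal one function $f\ge0$. Then
\[M_n(\ff)(x)=f(x)^{\sigma-1}\,\frac1n\sum_{i=0}^{n-1}f(T_1^ix)^\sigma.\]
If $s<\sigma$, take an irrational rotation $T_1$ and $f\ge1$ in $L^s\setminus L^\sigma$. The averages tend to infinity almost everywhere, so \eqref{weak} fails. If $s=\sigma$, then $p=\sigma/(2\sigma-1)$. Take $X=\Z/L\Z=\{1,\dots,L\}$, $T_1x=x-1$, and $f(x)=x^{-1/\sigma}$. Then
\[|M_x(\ff)(x)-M_1(\ff)(x)|^p=\frac1x\Big(\sum_{i=2}^x\frac1i\Big)^p.\]
For large $L$ it follows that $\|V^\varrho(M_n(\ff))\|_{L^p(X)}^p\ge cL^{-1}(\log L)^{1+p}$ with $c>0$, whereas $\prod_j\|f_j\|_{L^\sigma(X)}^p\le CL^{-1}\log L$. So the $L^p$ bound fails, and Theorem \ref{thm:point} is proved.

\begin{thebibliography}{99}

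\bibitem{As} I. Assani, \emph{Pointwise convergence of ergodic averages along cubes}, J. Anal. Math. 110 (2010).

\bibitem{Au} T. Austin, \emph{On the norm convergence of non-conventional ergodic averages}, Ergodic Theory Dynam. Systems 30 (2010).

\bibitem{B} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989).

\bibitem{C} A. P. Calder\'on, \emph{Ergodic theory and translation-invariant operators}, Proc. Nat. Acad. Sci. USA 59 (1968).

\bibitem{CF} Q. Chu and N. Frantzikinakis, \emph{Pointwise convergence for cubic and polynomial ergodic averages of non-commuting transformations}, arXiv:1006.5239.

\bibitem{DS16} S. Donoso and W. Sun, \emph{A pointwise cubic average for two commuting transformations}, Israel J. Math. 216 (2016).

\bibitem{DS18} S. Donoso and W. Sun, \emph{Pointwise convergence of some multiple ergodic averages}, Adv. Math. 330 (2018).

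\bibitem{vD} F. van Doorn, P. Durcik, J. Roos, L. Slav\'ikov\'a, and C. Thiele, \emph{A blueprint for the formalization of norm-variation of multiple ergodic averages for commuting transformations}, arXiv:2608.27321.

\bibitem{DKST} P. Durcik, V. Kova\v c, K. A. \v Skreb, and C. Thiele, \emph{Norm-variation of ergodic averages with respect to two commuting transformations}, Ergodic Theory Dynam. Systems 39 (2019).

\bibitem{DSk} P. Durcik and K. A. \v Skreb, \emph{Norm-variation of cubic ergodic averages}, arXiv:1903.04370.

\bibitem{DST22} P. Durcik, L. Slav\'ikov\'a, and C. Thiele, \emph{Local bounds for singular Brascamp--Lieb forms with cubical structure}, arXiv:2112.15101.

\bibitem{DST26} P. Durcik, L. Slav\'ikov\'a, and C. Thiele, \emph{Norm-variation of triple ergodic averages for commuting transformations}, Anal. PDE 19 (2026).

\bibitem{DT} P. Durcik and C. Thiele, \emph{Singular Brascamp--Lieb inequalities with cubical structure}, arXiv:1809.08688.

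\bibitem{F} H. Finner, \emph{A generalization of H\"older's inequality and some probability inequalities}, Ann. Probab. 20 (1992).

\bibitem{H} B. Host, \emph{Ergodic seminorms for commuting transformations and applications}, Studia Math. 195 (2009).

\bibitem{HSY} W. Huang, S. Shao, and X. Ye, \emph{Pointwise convergence of multiple ergodic averages and strictly ergodic models}, J. Anal. Math. 139 (2019).

\bibitem{JKRW} R. L. Jones, R. Kaufman, J. M. Rosenblatt, and M. Wierdl, \emph{Oscillation in ergodic theory}, Ergodic Theory Dynam. Systems 18 (1998).

\bibitem{JOR} R. L. Jones, I. V. Ostrovskii, and J. M. Rosenblatt, \emph{Square functions in ergodic theory}, Ergodic Theory Dynam. Systems 16 (1996).

\bibitem{JSW} R. L. Jones, A. Seeger, and J. Wright, \emph{Strong variational and jump inequalities in harmonic analysis}, Trans. Amer. Math. Soc. 360 (2008).

\bibitem{K11} V. Kova\v c, \emph{Bellman function technique for multilinear estimates and an application to generalized paraproducts}, Indiana Univ. Math. J. 60 (2011).

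\bibitem{K12} V. Kova\v c, \emph{Boundedness of the twisted paraproduct}, Rev. Mat. Iberoam. 28 (2012).

\bibitem{OA1} OpenAI, \emph{The maximal triangular Hilbert transform at the symmetric point}, preprint (2026), github.com/openai/math.

\bibitem{OA2} OpenAI, \emph{Annular variation of the triangular Hilbert transform at the symmetric point}, preprint (2026), github.com/openai/math.

\bibitem{St} M. Stip\v ci\'c, \emph{$T(1)$ theorem for dyadic singular integral forms associated with hypergraphs}, arXiv:1902.10462.

\bibitem{Ta} S. J. Taylor, \emph{Exact asymptotic estimates of Brownian path variation}, Duke Math. J. 39 (1972).

\end{thebibliography}

\end{document}
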